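# Voiculescu–Brown entropy: quotients, tensor products and generic automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle four basic problems about the topological entropy of Voiculescu and Brown. An automorphism of zero entropy can have a quotient of infinite entropy. The tensor product formula fails, already on the CAR algebra and the Jiang–Su algebra $\mathcal Z$. The Toeplitz algebra has an inner automorphism of infinite entropy, which disproves Brown's type I conjecture. Finally, a generic automorphism of any unital separable exact $\mathcal Z$-stable $C^*$-algebra has infinite entropy, from which it follows that positive entropy is not detected by the dynamics on the state space.

## 1. Introduction

Voiculescu [V] and Brown [B1] extended topological entropy to an invariant $\mathrm{ht}(\alpha)$ of automorphisms of exact $C^*$-algebras. Kerr and Li [KL] introduced a Banach space analogue $\mathrm{hc}(\alpha)$. They proved that $\mathrm{hc}(\alpha)>0$ if and only if the induced homeomorphism of the dual unit ball has positive entropy, if and only if some orbit spans $\ell_1$ along a set of times of positive density. They deduced that zero $\mathrm{hc}$ passes to quotients and extensions, and that inner automorphisms of type I algebras have zero $\mathrm{hc}$.

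For $\mathrm{ht}$ itself, the following problems have, to my knowledge, remained open.

1. **Quotients.** Can $\mathrm{ht}$ increase on passing to a quotient? Kerr [K1, Introduction] notes that it is not even known whether a system of zero entropy can have a quotient of positive entropy. He proved that this cannot happen if the quotient has positive entropy on its state space.

2. **Tensor products.** One has
$$\max(\mathrm{ht}(\alpha),\mathrm{ht}(\beta))\le \mathrm{ht}(\alpha\otimes\beta)\le \mathrm{ht}(\alpha)+\mathrm{ht}(\beta)$$
by [V, B1]. Is the second inequality always an equality, as it is classically? See [BDS, Introduction]. The formula for the measure-theoretic Connes–Narnhofer–Thirring (CNT) entropy is known to fail, in the opposite direction [NST].

3. **Brown's conjecture.** Do inner automorphisms of unital separable type I algebras have zero $\mathrm{ht}$? Brown conjectured that they do [B2]. This holds for CNT entropy [NS] and for $\mathrm{hc}$ [KL, Theorem 6.4].

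4. **Positive entropy and $\ell_1$.** We have $\mathrm{hc}(\alpha)>0\Rightarrow\mathrm{ht}(\alpha)>0$ by [K1, KL]. Does the converse hold [K2]? Can $\mathrm{ht}(\alpha)$ exceed $\mathrm{hc}(\alpha)$ at all [KL, Question 4.5]? The converse was known to fail for operator spaces [KL, Example 4.3].

We answer all four. Tensor products are minimal throughout.

**Theorem A.** *There are a unital separable $C^*$-algebra $A$, all of whose irreducible representations are finite-dimensional, a unitary $u\in A$, and a surjective $*$-homomorphism $\pi:A\to B$ such that*
$$\mathrm{ht}(\operatorname{Ad}u)=0,\qquad \mathrm{ht}(\operatorname{Ad}\pi(u))=\infty .$$
*Moreover, $B$ has an ideal such that $\operatorname{Ad}\pi(u)$ has zero entropy on the ideal and acts trivially on the quotient.*

Thus zero entropy is preserved neither by quotients nor by extensions.

**Theorem B.** *Let $A$ and $B$ be nonzero exact $\mathcal Z$-stable $C^*$-algebras. Let $a,b,c\in[0,\infty]$ satisfy $\max(a,b)\le c\le a+b$. Then there are $\alpha\in\operatorname{Aut}(A)$ and $\beta\in\operatorname{Aut}(B)$ with*
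$$\mathrm{ht}(\alpha)=a,\qquad \mathrm{ht}(\beta)=b,\qquad \mathrm{ht}(\alpha\otimes\beta)=c .$$

**Theorem C.** *Let $A\subseteq B(\ell_2)$ be an exact $C^*$-algebra properly containing $\mathcal K+\mathbb C1$, for example the Toeplitz algebra. Then $\mathrm{ht}(\operatorname{Ad}u)=\infty$ for some unitary $u\in1+\mathcal K$.*

**Theorem D.** *Let $A$ be a unital separable exact $\mathcal Z$-stable $C^*$-algebra. Then $\mathrm{ht}=\infty$ on a dense $G_\delta$ subset of $\operatorname{Aut}(A)$, in the point-norm topology.*

For UHF algebras, $\mathcal O_2$ and $\mathcal Z$, a generic automorphism has $\mathrm{hc}=0$ [KL, Proposition 8.7]. On these algebras a generic automorphism therefore has $\mathrm{hc}=0$ and $\mathrm{ht}=\infty$. This answers Problem 4.

Density of infinite entropy in Theorem D was known (see [KL, JN]). Genericity was known for a specially constructed simple AF algebra [K3], and for certain classifiable algebras whose extremal traces form a manifold or a Hilbert cube [JN]. Jacelon and Neagu ask when it holds. Theorem D covers every unital classifiable $C^*$-algebra.

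The proof of Theorem B also gives the following.

**Theorem E.** *Let $A$ be a unital exact $\mathcal Z$-stable $C^*$-algebra. For every $c\in[0,\infty]$ there is $\alpha\in\operatorname{Aut}(A)$ with $\mathrm{ht}(\alpha)=\mathrm{hc}(\alpha)=c$.*

For $\mathrm{ht}$ this was known for Kirchberg algebras [BDS]. For $\mathrm{hc}$ it answers [KL, Question 9.4].

The main new ingredient is Lemma 3.2. An average $h$ of $m$ single-site projections almost commutes with every single-site operator. Together with suitable single-site operators it therefore looks like a quotient of a small algebra. Nevertheless these operators can be arbitrarily expensive to approximate. Adjoining the small algebra as a direct summand makes them cheap to approximate, and this is the mechanism behind Theorem A.

## 2. Approximation rank

We abbreviate "completely contractive" to c.c. For a finite set $\Omega\subset B(H)$ and $\delta>0$, let $r(\Omega,\delta)$ be the least $R$ for which there are c.c. maps
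$$\varphi:\operatorname{span}\Omega\to M_R,\qquad \psi:M_R\to B(H)$$
with $\|\psi\varphi(x)-x\|<\delta$ for all $x\in\Omega$. It is finite when $\Omega$ lies in an exact $C^*$-algebra.

The *rank* of $\bigoplus_i M_{n_i}$ is $\sum_i n_i$. Any finite-dimensional $C^*$-algebra of rank $R$ can be used in place of $M_R$.

Given an automorphism $\alpha$, write $\Omega_n=\bigcup_{i=0}^{n-1}\alpha^i(\Omega)$. By a theorem of Pop and Smith [PS, Theorem 3.7] (see also [KL, Section 4]),
$$\mathrm{ht}(\alpha)=\sup_{\Omega,\delta}\ \limsup_{n\to\infty}\frac1n\log r(\Omega_n,\delta).$$

The following facts are immediate from the definition and Wittstock's extension theorem.

* **(R1)** The number $r(\Omega,\delta)$ is invariant under complete isometries of $\operatorname{span}\Omega$. If $\Omega$ lies in a finite-dimensional $C^*$-algebra, it is at most the rank of that algebra.
* **(R2)** Let $C>0$. Suppose every element of $\Omega'$ is within $\varepsilon$ of a linear combination of elements of $\Omega$ whose coefficients have $\ell_1$-norm at most $C$. Then $r(\Omega',C\delta+2\varepsilon)\le r(\Omega,\delta)$.
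* **(R3)** If $\Omega$ lies in a finite direct sum of $C^*$-algebras and has coordinate projections $\Omega^{(i)}$, then $r(\Omega,\delta)\le\sum_i r(\Omega^{(i)},\delta)$.
* **(R4)** For sets of contractions, $r(\Omega\otimes\Omega',2\delta)\le r(\Omega,\delta)\,r(\Omega',\delta)$.

Consequently the supremum defining $\mathrm{ht}$ may be restricted to finite subsets of any set with dense linear span. Entropy is monotone under equivariant complete isometries, continuous along increasing unions of invariant subalgebras, and subadditive on tensor products. In particular, tensoring with an automorphism of zero entropy does not change entropy.

For unital commutative algebras, both $\mathrm{ht}$ and $\mathrm{hc}$ equal the classical topological entropy [KL, Proposition 3.1].

## 3. Two lower bounds

Call a tuple of unitaries $w_1,\dots,w_k\in M_d$ a *$\lambda$-expander*, where $0<\lambda<1$, if the map
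$$E(X)=\frac1k\sum_j w_j^*Xw_j$$
satisfies $\|E(X)\|_2\le\lambda\|X\|_2$ whenever $\operatorname{Tr}X=0$. Schatten norms are taken with respect to $\operatorname{Tr}$.

We use the standard construction from property (T). Let $G_1\subset GL_3(\mathbb Z)$ be the group of the 48 signed permutation matrices. Let $G_2$ be the group of order two generated by $\left(\begin{smallmatrix}1&1\\0&-1\end{smallmatrix}\right)\oplus 1$. The product of this involution with $\operatorname{diag}(1,-1,1)$ is an elementary matrix, so $G_1\cup G_2$ generates $GL_3(\mathbb Z)$. Write
$$G_1\cup G_2=\{g_1,\dots,g_k\},\qquad k=49 .$$
This set is symmetric and contains the identity. Since $GL_3(\mathbb Z)$ has property (T) [BHV], there is $\lambda\in(0,1)$ such that $\|\frac1k\sum_j\rho(g_j)\|\le\lambda$ for every unitary representation $\rho$ without nonzero invariant vectors.

For a prime $p$, the group acts doubly transitively on the projective plane over $\mathbb F_p$. The functions of mean zero therefore carry an irreducible representation $\rho_d$ of dimension $d=p^2+p$. By Schur's lemma, the unitaries
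$$w_j=\rho_d(g_j)\qquad(1\le j\le k)$$
form a $\lambda$-expander, which we call the *standard expander* in $M_d$.

Let $\mathcal D$ be the set of these dimensions. By Bertrand's postulate, $\mathcal D$ meets $[x,6x]$ for every $x\ge1$.

The first lower bound is a variant of arguments of Pisier [P]. It applies to arbitrary expanders.

**Lemma 3.1.** *Let $w_1,\dots,w_l\in M_d$ be a $\mu$-expander. Let $x_1,\dots,x_l$ be contractions, and suppose that some c.c. map sends $x_j$ to $w_j$ for every $j$. Then*
$$r\Big(\{x_1,\dots,x_l\},\frac{1-\mu}4\Big)\ge\frac{1-\mu}2\,d .$$

*Proof.* Put $\delta=(1-\mu)/4$. Take an approximation $(\varphi,\psi)$ through $M_R$ and set $b_j=\varphi(x_j)$. Extending the given c.c. map and composing it with $\psi$, we obtain a c.c. map that sends each $b_j$ to within $\delta$ of $w_j$. Since $\|\sum w_j\otimes\bar w_j\|=l$, it follows that $\|\sum b_j\otimes\bar w_j\|\ge l(1-\delta)$.

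Hence there are $R\times d$ matrices $X,Y$ with $\|X\|_2=\|Y\|_2=1$ and
$$\Big|\sum_j\operatorname{Tr}(Y^*b_jXw_j^*)\Big|\ge l(1-\delta).$$
By polar decomposition, the $j$th term equals
$$\operatorname{Tr}\big(|Y|^{1/2}c_j|X|^{1/2}\cdot|X|^{1/2}w_j^*|Y|^{1/2}\big)$$
for a contraction $c_j\in M_d$. The first factor has Hilbert–Schmidt norm at most 1 by Hölder's inequality. Cauchy–Schwarz now gives
$$(1-\delta)^2\le\operatorname{Tr}\big(|X|\,E(|Y|)\big)\le\mu+\frac{\operatorname{Tr}|X|\,\operatorname{Tr}|Y|}{d}\le\mu+\frac Rd .$$
The last step uses that $|X|$ and $|Y|$ have rank at most $R$. Finally, $(1-\delta)^2-\mu\ge(1-\mu)/2$. ∎

The hypothesis of Lemma 3.1 lifts through quotient maps, so that lemma cannot prove Theorem A. The next lower bound does not lift.

Fix $d\in\mathcal D$, with standard expander $(w_j)$. Let $e_{ab}$ be the matrix units of $M_k$, and define the projection
$$q=\frac1k\sum_{a,b}e_{ab}\otimes w_aw_b^*\in M_k\otimes M_d .$$
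On $K=(\mathbb C^k\otimes\mathbb C^d)^{\otimes m}$, write $x^{(i)}$ for an operator $x$ acting on the $i$th factor, which we call the $i$th *site*. Identify $e_{ab}$ with $e_{ab}\otimes1$. Put
$$h_{m,d}=\frac1m\sum_{i=1}^m q^{(i)},\qquad 
\Sigma_{m,d}=\{h_{m,d}\}\cup\{e_{ab}^{(i)}: a,b\le k,\ i\le m\},\qquad 
\delta_0=\frac{1-\lambda}{2(k+1)} .$$

**Lemma 3.2.** *For all $m\ge1$ and $d\in\mathcal D$, we have $r(\Sigma_{m,d},\delta_0)\ge d/2$.*

*Proof.* **One site.** Adjoin a reference space $\mathbb C^d$. Identify $\mathbb C^d\otimes\mathbb C^d$ with the Hilbert space $M_d$, so that operators on the first factor are left multiplications and operators on the reference factor are right multiplications. Define isometries $V,V':M_d\to\mathbb C^k\otimes M_d$ by
$$VX=k^{-1/2}\sum_a e_a\otimes w_aX,\qquad V'X=k^{-1/2}\sum_a e_a\otimes Xw_a .$$
Then $V^*V'=E$ and $VV^*=q\otimes1$, while
$$q':=V'V'^*=\frac1k\sum_{a,b}e_{ab}\otimes1\otimes v_{ab}$$
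for certain unitaries $v_{ab}$ on the reference space.

Let $P$ be the projection onto the unit vector $\xi=V(d^{-1/2}1)=V'(d^{-1/2}1)$. The expander property gives $\|(q\otimes1-P)(q'-P)\|\le\lambda$. Any two projections $e,f$ satisfy $\|e+f\|\le1+\|ef\|$. Therefore
$$0\le q\otimes1+q'\le(1+\lambda)1+(1-\lambda)P. \tag{1}$$
Note that $\xi=d^{-1/2}\sum_{j=1}^d f_j\otimes e_j$, where the $f_j$ are orthonormal vectors of the site and $(e_j)$ is an orthonormal basis of the reference space.

**All sites.** Give each site its own reference space. On $K\otimes(\mathbb C^d)^{\otimes m}$ put
$$T=h_{m,d}\otimes1+\frac1{mk}\sum_{i,a,b}e_{ab}^{(i)}\otimes v_{ab}^{(i)} .$$
This is the average over the sites of the operators $q\otimes 1+q'$. Hence $\|T\|=2$, attained at $\xi^{\otimes m}$, and (1) gives
$$0\le T\le(1+\lambda)1+\frac{1-\lambda}m\sum_iP^{(i)}. \tag{2}$$

Let $(\varphi,\psi)$ be a $\delta_0$-approximation of $\Sigma_{m,d}$ through $M_R$. In the formula defining $T$, the coefficients of the elements of $\Sigma_{m,d}$ have norms summing to $k+1$, independently of $m$. Thus
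$$\|(\varphi\otimes\mathrm{id})(T)\|\ge2-(k+1)\delta_0=1+\lambda+\frac{1-\lambda}2. \tag{3}$$

By the factorization theorem for c.c. maps, $\varphi(x)=W_1^*(x\otimes1)W_2$ for some Hilbert space $K'$ and contractions $W_1,W_2:\mathbb C^R\to K\otimes K'$. Let $\eta\in\mathbb C^R\otimes(\mathbb C^d)^{\otimes m}$ be a unit vector, and put $\zeta=(W_s\otimes1)\eta$ with $s\in\{1,2\}$. Then $\|\zeta\|\le1$. Viewed as a matrix between $K\otimes K'$ and the total reference space, $\zeta$ has rank at most $R$.

Fix $i$. Expand $\zeta$ in orthonormal bases of all tensor factors other than the $i$th site and its reference space. Each coefficient vector $\zeta_\nu$ is a submatrix of $\zeta$, so it has rank at most $R$. Consequently
$$|\langle\zeta_\nu,\xi\rangle|\le d^{-1/2}\|\zeta_\nu\|_1\le(R/d)^{1/2}\|\zeta_\nu\|_2 .$$
This is the usual Schmidt-rank bound for the overlap with a maximally entangled vector. Summing the squares over $\nu$ gives $\langle P^{(i)}\zeta,\zeta\rangle\le R/d$.

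By (2), and Cauchy–Schwarz for the positive operator $T$,
$$\|(\varphi\otimes\mathrm{id})(T)\|\le1+\lambda+(1-\lambda)R/d .$$
Comparing with (3) gives $R\ge d/2$. ∎

## 4. Quotients: proof of Theorem A

### The construction

Define integers by
$$N_1=1,\qquad t_m=mN_m,\qquad N_{m+1}=2mt_m .$$
Then $N_m\ge2^{m-1}$, and $2t_l$ divides $t_m$ whenever $l<m$. Choose $d_m\in\mathcal D$ with $d_m\ge\exp(mt_{m+1})$. Put
$$K_m=(\mathbb C^k\otimes\mathbb C^{d_m})^{\otimes m}\otimes\mathbb C^2,\qquad h_m=h_{m,d_m}\otimes1 .$$

Let $s_m$ be the unitary that cyclically permutes the sites, so that $s_mx^{(i)}s_m^*=x^{(i+1)}$. Let $D_m\subset B(K_m)$ be the algebra generated by the copies of $M_k$ at all sites, by $s_m$, and by the last factor $M_2$.

Write $s_m=s'_m\otimes s''_m$, where the two factors permute the spaces $\mathbb C^k$ and the spaces $\mathbb C^{d_m}$ respectively. Then $D_m\cong M_k^{\otimes m}\otimes C^*(s_m'')\otimes M_2$. Hence
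$$\operatorname{rank}D_m\le2mk^m, \tag{4}$$
whatever the size of $d_m$.

Using the principal root, define
$$u_m=s_m^{1/N_m}\otimes\operatorname{diag}(e^{\pi \mathrm i/t_m},1)\in D_m .$$
Then
$$[u_m,h_m]=0,\qquad\|u_m-1\|\le\frac{2\pi}{N_m},\qquad u_m^{t_m}=1\otimes\operatorname{diag}(-1,1). \tag{5}$$
Embed $F=M_k\otimes M_2$ in every $D_m$, using the first site and the last factor. For $a\in F$ we have $\|[h_m,a]\|\le2\|a\|/m$.

Let $X_m=\{l2^{-m}:0\le l\le2^m\}$ and
$$A_m=B(K_m)\oplus C(X_m,D_m).$$
Embed $D_m$ diagonally in $A_m$, using constant functions in the second summand. Let $\tilde h_m=h_m\oplus\iota$, where $\iota(t)=t1$.

In $\prod_mA_m$, put $h=(\tilde h_m)_m$ and $u=(u_m)_m$, and embed $F$ diagonally. Let $J=\bigoplus_mA_m$ be the $c_0$-sum, and set
$$A=C^*(J,h,F).$$
By (5), $u\in1+J$ and $[u,h]=0$.

The element $h$ commutes with $F$ modulo $J$, so $A/J$ is a quotient of $C([0,1],F)$. Therefore every irreducible representation of $A$ is finite-dimensional, and the set
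$$\bigcup_mA_m\ \cup\ \{h^ja:j\ge0,\ a\in F,\ \|a\|\le1\} \tag{6}$$
has dense span in $A$.

Let $\pi:A\to\prod_mB(K_m)$ be the projection onto the first summands, and put $B=\pi(A)$.

### The entropy on $A$ is zero

Fix $\delta>0$ and a finite subset $\Omega$ of (6). Let $j_0$ bound the exponents occurring in $\Omega$. Choose $L=2^\nu$ with $j_0/L<\delta/2$. Choose continuous functions $f_0,\dots,f_L\ge0$ on $[0,1]$ such that $\sum f_l^2=1$ and $f_l$ is supported within distance $1/L$ of $l/L$.

By polynomial approximation there is $\eta>0$ with the following property. If $x$ is a positive contraction and $y$ is a contraction with $\|[x,y]\|\le\eta$, then $\sum_l\|[f_l(x),y]\|<\delta/2$. For such $x,y$ it follows that
$$\Big\|\sum_{l=0}^L(l/L)^jf_l(x)\,y\,f_l(x)-x^jy\Big\|<\delta\qquad(0\le j\le j_0). \tag{7}$$
Choose $m_0\ge\nu$ such that $2/m_0\le\eta$ and the elements of $\Omega$ taken from $\bigcup A_m$ vanish in all coordinates $m\ge m_0$.

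For $m\ge m_0$, define unital completely positive maps
$$\varphi_m:A_m\to D_m^{L+1},\qquad\varphi_m(b\oplus f)=(f(l/L))_{l},$$
$$\psi_m:D_m^{L+1}\to A_m,\qquad\psi_m((y_l)_l)=\sum_lf_l(\tilde h_m)\,y_l\,f_l(\tilde h_m).$$
The $m$th coordinate of $u^ih^jau^{-i}$ is $\tilde h_m^jy$, where $y=u_m^iau_m^{-i}\in D_m$. By (5) we have $\|[\tilde h_m,y]\|\le2/m$. Also $\varphi_m(\tilde h_m^jy)=((l/L)^jy)_l$. So (4) and (7) show that the $m$th coordinate of $\Omega_n$ satisfies
$$r(\Omega_n^{(m)},\delta)\le2(L+1)mk^m\qquad\text{for every }n .$$

Let $M=M(n)$ be the least integer $M\ge m_0$ with $4\pi n/N_M\le\delta$. Then $M=O(\log n)$. On the tail $\prod_{m\ge M}A_m$, every element of $\Omega_n$ is within $\delta$ of an element of $\Omega$, by (5).

The tail of $\Omega$ has a $\delta$-approximation through $F^{L+1}$. Indeed, apply $\varphi_M$ to the $M$th coordinate, and return to the whole tail by $(y_l)\mapsto\sum f_l(h)y_lf_l(h)$. The error is again controlled by (7).

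By (R2) and (R3),
$$r(\Omega_n,3\delta)\le\sum_{m<m_0}\operatorname{rank}A_m+2(L+1)\sum_{m<M}mk^m+2k(L+1).$$
The right side is bounded by a polynomial in $n$. Hence $\mathrm{ht}(\operatorname{Ad}u)=0$.

### The entropy on $B$ is infinite

Put $\beta=\operatorname{Ad}\pi(u)$ and suppress $\pi$ from the notation. Let $z=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\in M_2\subset F$, and take
$$\Omega=\{hz\}\cup\{e_{ab}z:a,b\le k\}\subset B .$$
Since $r$ is not monotone under quotients, we must isolate a single coordinate within the linear span of the orbit of $\Omega$.

Fix $m$. Let $y$ be $hz$, or one of the elements $\beta^{iN_m}(e_{ab}z)$ with $0\le i<m$. By (5), the $l$th coordinate of $\frac12(y-\beta^{t_m}(y))$

* is zero for $l<m$, because $u_l^{t_m}=1$;
* equals $y_m$ for $l=m$;
* has norm at most $2\pi t_m/N_{m+1}=\pi/m$ for $l>m$.

Up to scalars of modulus one, the elements $y_m$ are precisely the elements of $\Sigma_{m,d_m}\otimes z$. So for large $m$, (R1), (R2) and Lemma 3.2 give
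$$r(\Omega_n,\delta_0/2)\ge r(\Sigma_{m,d_m},\delta_0)\ge d_m/2\qquad(n\ge2t_m).$$
Applying this for $2t_m\le n<2t_{m+1}$, we obtain $\frac1n\log r(\Omega_n,\delta_0/2)\to\infty$.

Finally, the ideal $\bigoplus_mB(K_m)$ of $B$ is the closure of an increasing union of invariant finite-dimensional subalgebras, so $\beta$ has zero entropy on it. It contains $\pi(u)-1$, so $\beta$ acts trivially on the quotient. ∎

## 5. Inner automorphisms and generic automorphisms

For $d\in\mathcal D$ with standard expander $(w_j)$, put
$$\sigma_j=\begin{pmatrix}0&w_j\\w_j^*&0\end{pmatrix}\in M_{2d},\qquad\delta_1=\frac{1-\lambda}4 .$$
Each $\sigma_j$ is self-adjoint, with eigenvalues $\pm1$ of multiplicity $d$. Lemma 3.1 has the following consequence.

> $(\ast)$ If $x_1,\dots,x_k$ are contractions and a c.c. map sends each $x_j$ to $\sigma_j$, then $r(\{x_1,\dots,x_k\},\delta_1)\ge(1-\lambda)d/2$.

### Proof of Theorem C

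Some self-adjoint element of $A$ has at least two points in its essential spectrum. By functional calculus, $A$ contains a self-adjoint contraction $x$ whose essential spectrum contains $\pm1$. By the Weyl–von Neumann theorem, after a compact perturbation we may assume that $x$ is a self-adjoint contraction having $\pm1$ as eigenvalues of infinite multiplicity.

Choose $d_m\in\mathcal D$ with $d_m\ge e^{m^2}$. For each $m$ and each $j\le k$, choose an isometry $V_{m,j}:\mathbb C^{2d_m}\to\ell_2$ with $xV_{m,j}=V_{m,j}\sigma_j$. We can do this so that all the ranges are mutually orthogonal.

Let $Y_m$ be the unitary on $\bigoplus_j\operatorname{ran}V_{m,j}$ given by $Y_mV_{m,j+1}=V_{m,j}$, with indices modulo $k$. Using principal roots, put
$$u=\bigoplus_mY_m^{1/m}\oplus1\in1+\mathcal K .$$
Then
$$V_{m,1}^*\,u^{(j-1)m}xu^{-(j-1)m}\,V_{m,1}=V_{m,j}^*xV_{m,j}=\sigma_j .$$
By $(\ast)$, $r(\{x\}_{km},\delta_1)\ge(1-\lambda)e^{m^2}/2$ for every $m$. Hence $\mathrm{ht}(\operatorname{Ad}u)=\infty$. ∎

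### Proof of Theorem D

Fix a unital copy of $\mathcal Z$ in $A$. By functional calculus there are a self-adjoint contraction $x\in\mathcal Z$ and nonzero $y_\pm\in\mathcal Z$ with $xy_\pm=\pm y_\pm$. A unital representation of $\mathcal Z$ is faithful, and its image contains no nonzero compact operator. So in every irreducible representation of $A$, the eigenvalues $\pm1$ of $x$ have infinite multiplicity.

For $p\in\mathbb N$ define
$$U_p(\delta)=\{\alpha\in\operatorname{Aut}(A): r(\{x,\alpha(x),\dots,\alpha^{n-1}(x)\},\delta)>e^{pn}\text{ for some }n\ge p\}.$$
By (R2), $U_p(\delta_1)$ lies in the interior of $U_p(\delta_1/3)$. Every element of $\bigcap_pU_p(\delta_1/3)$ has infinite entropy. Since $\operatorname{Aut}(A)$ is Polish, it suffices to show that each $U_p(\delta_1)$ is dense.

**Step 1.** Call $\alpha$ *free at* an irreducible representation $\rho$ if the representations $\rho\circ\alpha^i$, $i\in\mathbb Z$, are pairwise inequivalent. We show that the automorphisms which are free at some $\rho$ are dense.

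Let $\gamma$ be the shift on $\mathcal Z^{\otimes\mathbb Z}\cong\mathcal Z$ [JS]. Choose inequivalent pure states $\omega_0,\omega_1$ of $\mathcal Z$. Let $\rho_1$ be the GNS representation of the product state with $\omega_1$ in position 0 and $\omega_0$ elsewhere. It is irreducible, and restricting to individual tensor factors shows that $\gamma$ is free at $\rho_1$.

For any $\alpha\in\operatorname{Aut}(A)$ and any irreducible representation $\rho_0$ of $A$, restriction to $1\otimes\mathcal Z$ shows that $\alpha\otimes\gamma$ is free at $\rho_0\otimes\rho_1$. By [KL, Lemma 8.8], there are isomorphisms $\Phi:A\to A\otimes\mathcal Z$ arbitrarily close to $a\mapsto a\otimes1$ on any finite set. The automorphisms $\Phi^{-1}(\alpha\otimes\gamma)\Phi$ then approximate $\alpha$.

**Step 2.** Suppose $\alpha$ is free at $\rho:A\to B(H)$. Fix $N\ge p$ and any $d\in\mathcal D$. For $1\le j\le k$, choose isometries $V_j:\mathbb C^{2d}\to H$ with
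$$\rho(\alpha^{(j-1)N}(x))V_j=V_j\sigma_j .$$
Let $K$ be the span of their ranges. Choose unitaries $Y_j$ on $K$ with $Y_1=1$ and $Y_jV_j=V_1$. Write $Y_j^*Y_{j+1}=e^{\mathrm iH_j}$, where $H_j$ is self-adjoint and $\|H_j\|\le\pi$.

We apply Kadison's transitivity theorem for finitely many inequivalent irreducible representations [D, 2.8.3]. It gives a self-adjoint $b\in A$ with
$$\rho(\alpha^i(b))|_K=H_j/N\qquad\text{for }(j-1)N\le i<jN,\quad1\le j<k .$$
The subspace $K$ reduces these operators. We may therefore truncate $b$ by functional calculus and assume $\|b\|\le\pi/N$.

Put $v=e^{\mathrm ib}$ and $\beta=\operatorname{Ad}v\circ\alpha$. Then $\|\beta-\alpha\|\le2\pi/N$ and
$$\beta^i=\operatorname{Ad}\big(v\,\alpha(v)\cdots\alpha^{i-1}(v)\big)\circ\alpha^i .$$
For $i=(j-1)N$, the image under $\rho$ of the displayed product restricts to $Y_j$ on $K$. Thus
$$V_1^*\rho(\beta^{(j-1)N}(x))V_1=V_j^*\rho(\alpha^{(j-1)N}(x))V_j=\sigma_j .$$
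By $(\ast)$, the first $kN$ iterates of $x$ under $\beta$ have $r(\,\cdot\,,\delta_1)\ge(1-\lambda)d/2$. Taking $d$ large gives $\beta\in U_p(\delta_1)$. Since $N$ was arbitrary, $\alpha$ lies in the closure of $U_p(\delta_1)$. ∎

## 6. Prescribing the entropy of a tensor product

Call a system $(B,\beta)$ *residually finite* if $B$ is unital, separable and nuclear, and has a separating sequence of unital finite-dimensional representations $\pi_j$ with $\pi_j\circ\beta=\operatorname{Ad}v_j\circ\pi_j$ for some unitaries $v_j$.

**Proposition 6.1.** *To each bounded sequence $\kappa=(\kappa_m)_{m\ge3}$ of nonnegative numbers one can associate a residually finite system $(B_\kappa,\beta_\kappa)$, with $B_\kappa$ of type I, such that for all $\kappa,\kappa'$,*
$$\mathrm{ht}(\beta_\kappa)=\limsup_m\kappa_m,\qquad\mathrm{ht}(\beta_\kappa\otimes\beta_{\kappa'})=\limsup_m(\kappa_m+\kappa'_m).$$

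*Proof.* **Construction.** Put $S_m=m!$ and $T_m=S_m^2$. Choose $d_m\in\mathcal D$ with
$$e^{\kappa_mT_m}\le d_m\le6e^{\kappa_mT_m}.$$
Let $A_m=C(\mathbb Z/2T_m\mathbb Z,M_{d_m})$ and $J=\bigoplus_mA_m$. Let $\beta$ act on $\prod_mA_m$ by $\beta(y)_m(\theta)=y_m(\theta+1)$.

Define $\chi_m(\theta)=\max(0,1-|\theta|/S_m)$, where $|\theta|$ is the cyclic distance from $\theta$ to $0$. The supports of $\chi_m$ and $\chi_m(\cdot-T_m)$ are more than $T_m-2S_m$ apart. We therefore obtain a $*$-homomorphism
$$\vartheta:C_0\big((0,1],C^*(G_1)\oplus C^*(G_2)\big)\to\prod_mA_m,$$
$$\vartheta(f_1,f_2)_m(\theta)=\rho_{d_m}\big(f_1(\chi_m(\theta))\big)+\rho_{d_m}\big(f_2(\chi_m(\theta-T_m))\big),$$
where $f_1(0)=f_2(0)=0$.

Set $B_\kappa=J+\operatorname{im}\vartheta+\mathbb C1$. This is a separable type I algebra. Uniform continuity gives $\beta(\vartheta(f))-\vartheta(f)\in J$, so $\beta$ restricts to an automorphism $\beta_\kappa$ of $B_\kappa$. The coordinate representations show that the system is residually finite.

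**Lower bounds.** For each generator $g_j$, choose $i\in\{1,2\}$ with $g_j\in G_i$. Let $x_j$ be the image under $\vartheta$ of the function $t\mapsto tg_j$ in the $i$th summand. Put $\Omega=\{x_1,\dots,x_k\}$.

Evaluation at $\theta=0$ in coordinate $m$ sends either $x_j$ or $\beta^{T_m}(x_j)$ to $\rho_{d_m}(g_j)$. By Lemma 3.1,
$$r(\Omega_{T_m+1},\delta_1)\ge(1-\lambda)d_m/2 .$$
Hence $\mathrm{ht}(\beta_\kappa)\ge\limsup\kappa_m$.

If $(w_j)$ and $(w'_j)$ are the standard expanders in $M_{d_m}$ and $M_{d'_m}$, then the $2k$ unitaries $w_j\otimes1$ and $1\otimes w'_j$ have averaging map $\frac12(E\otimes\mathrm{id}+\mathrm{id}\otimes E')$. They therefore form a $\frac{1+\lambda}2$-expander in $M_{d_md_m'}$. The same argument, applied to $(\Omega\otimes1)\cup(1\otimes\Omega')$, gives
$$\mathrm{ht}(\beta_\kappa\otimes\beta_{\kappa'})\ge\limsup(\kappa_m+\kappa'_m).$$

**Upper bounds.** Let $\Omega$ be a finite set of contractions, each of which is $1$, belongs to some $A_m$, or has the form $\vartheta(f)$ with $f$ Lipschitz. Such elements have dense span. Let $\Lambda>0$ bound the Lipschitz constants, and fix $\delta>0$.

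Each simple summand of $C^*(G_1)\oplus C^*(G_2)$ is either annihilated by $\rho_{d_m}$ for all large $m$, or survives for infinitely many $m$. Since $S_m\to\infty$, it follows that the kernel of the composition of $\vartheta$ with the projection onto $\prod_{m\ge M}A_m$ is independent of $M$ for large $M$. The image of this composition does not contain the unit. By (R1), the $M$th tail of $\Omega$ therefore has $r(\,\cdot\,,\delta)$ equal to a finite constant for all large $M$.

For large $n$, let $\mu=\mu(n)$ be the largest $m$ with $T_m-2S_m<n$. Let $M$ be the least integer greater than $\mu$ with $\Lambda n/S_M\le\delta$. We estimate $r(\Omega_n,3\delta)$ by (R3), splitting the coordinates into three groups.

* **Coordinates $m\le\mu$.** These contribute at most $\sum_{m\le\mu}2T_md_m$. Since $T_\mu\le n+o(n)$, $T_{\mu-1}=o(n)$ and $\kappa$ is bounded, this sum is at most $\exp(\kappa_\mu n+o(n))$.

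* **Coordinates $\mu<m<M$.** Here $n\le T_m-2S_m$, so $n$ consecutive residues cannot meet both supports. At each $\theta$, the values of all elements of $\Omega_n$ thus lie in a single one of the algebras $\rho_{d_m}(C^*(G_i))$, which has rank at most 48. Coordinate $m$ contributes at most $96T_m$. As $T_m\le(\Lambda n/\delta)^2$ and $T_m$ grows at least geometrically, the total is $O(n^2)$.

* **Coordinates $m\ge M$.** On this tail each element of $\Omega_n$ is within $\delta$ of an element of $\Omega$. By (R2), the tail contributes $O(1)$.

Therefore
$$\log r(\Omega_n,3\delta)\le\kappa_{\mu(n)}\,n+o(n).$$
The function $\mu(n)$ tends to infinity and does not depend on $\kappa$. This proves the upper bound for $\beta_\kappa$. By (R4), it also proves the upper bound for $\beta_\kappa\otimes\beta_{\kappa'}$. ∎

## 7. Transfer to the Jiang–Su algebra

We now move these examples to $\mathcal Z$. The construction is an equivariant version of the point-evaluation method familiar from Goodearl algebras. It plays the role that the entropy-preserving embeddings of [BDS] play for Kirchberg algebras.

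We use two facts about $\mathcal Z$.

* It is simple, has a unique trace $\tau$, and is the closure of an increasing union of unital dimension drop algebras $I$. These satisfy $C_0((0,1),M_N)\subset I\subset C([0,1],M_N)$, with $N\to\infty$ [JS].
* By the classification theorem (see [CGSTW]), every unital simple separable nuclear $\mathcal Z$-stable algebra that satisfies the UCT, has a unique tracial state, and has $(K_0,[1],K_1)\cong(\mathbb Z,1,0)$ is isomorphic to $\mathcal Z$.

**Lemma 7.1.** *If a unitary $z$ lies in one of these dimension drop algebras, then $\operatorname{Ad}z$ has zero entropy on $\mathcal Z$.*

*Proof.* By continuity and monotonicity, it suffices to treat an inner automorphism $\operatorname{Ad}z$ of $C([0,1],M_N)$. Embed this algebra in $C([0,1]\times U(N))\otimes M_N$ by $\hat f(s,g)=g^*f(s)g$. Then $\operatorname{Ad}z$ is the restriction of the automorphism induced by the homeomorphism $(s,g)\mapsto(s,z(s)^*g)$, tensored with $\mathrm{id}_{M_N}$. This homeomorphism covers the identity of $[0,1]$ and is isometric on fibres. It has zero entropy by [Bo, Theorem 17]. ∎

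**Proposition 7.2.** *For every residually finite system $(B,\beta)$ there is $\alpha\in\operatorname{Aut}(\mathcal Z)$ such that*
$$\mathrm{ht}(\alpha\otimes\gamma)=\mathrm{ht}(\beta\otimes\gamma)$$
*for every automorphism $\gamma$ of an exact $C^*$-algebra. In particular $\mathrm{ht}(\alpha)=\mathrm{ht}(\beta)$.*

*Proof.* Let $C=\{f\in C([0,1],B):f(0)\in\mathbb C1\}$, with the pointwise action $\tilde\beta$. We have equivariant complete isometries
$$B\to C\subset C([0,1])\otimes B,$$
the first being $b\mapsto(t\mapsto tb)$. They remain complete isometries after tensoring with an identity map. Hence
$$\mathrm{ht}(\tilde\beta\otimes\gamma)=\mathrm{ht}(\beta\otimes\gamma). \tag{8}$$

**The inductive system.** List the representations $\pi_j:B\to M_{n_j}$ so that each occurs infinitely often. Write $v_j=e^{\mathrm ib_j}$ with $b_j$ self-adjoint. Fix continuous functions $g,g':[0,1]\to[0,1]$ vanishing at both endpoints, such that $g$ attains the value 1 and $g'=1$ on the support of $g$.

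For each $j$, choose a dimension drop algebra $I_j\subset\mathcal Z$ from the union above, with matrix size $N_j>n_j$. For $f\in C$ and $s\in[0,1]$, define an element of $M_{N_j}(C)$ by
$$\Phi_j(f)(s)=\operatorname{diag}\Big(f(g(s)\,\cdot\,),\ \pi_j\big(f(g(s))\big),\ f(0),\dots,f(0)\Big).$$
The first block is the single entry $t\mapsto f(g(s)t)$ of $C$. All the other entries are scalar multiples of $1_C$.

Where $g(s)=0$, this matrix is the scalar $f(0)$. So $\Phi_j:C\to C\otimes I_j\subset C\otimes\mathcal Z$ is a unital $*$-homomorphism. It is injective because $g$ attains the value 1. The unitary
$$z_j(s)=\operatorname{diag}\big(1,e^{\mathrm ig'(s)b_j},1,\dots,1\big)$$
belongs to $I_j$, and $\Phi_j\circ\tilde\beta=(\tilde\beta\otimes\operatorname{Ad}z_j)\circ\Phi_j$.

Let $D$ be the inductive limit of the algebras $D_j=C\otimes\mathcal Z^{\otimes j}$ under the maps $\Phi_{j+1}\otimes\mathrm{id}$. The automorphisms
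$$\tilde\beta\otimes\operatorname{Ad}z_j\otimes\cdots\otimes\operatorname{Ad}z_1$$
are compatible, and define $\alpha_D\in\operatorname{Aut}(D)$. Put $\alpha=\alpha_D\otimes\mathrm{id}_{\mathcal Z}$. Lemma 7.1, equation (8) and continuity of entropy give $\mathrm{ht}(\alpha\otimes\gamma)=\mathrm{ht}(\beta\otimes\gamma)$. It remains to prove that $D\otimes\mathcal Z\cong\mathcal Z$.

**Simplicity.** Let $Q$ be a nonzero closed ideal of $D$. As $\mathcal Z$ is simple and nuclear, $Q\cap D_j=Q_j\otimes\mathcal Z^{\otimes j}$ for ideals $Q_j$ of $C$. Some $Q_j$ contains an element $f\neq0$.

Applying slice maps, we see that every matrix entry of every $\Phi_{j+1}(f)(s)$ lies in $Q_{j+1}$. Taking $g(s)=1$ gives $f\in Q_{j+1}$. By induction $f\in Q_l$ for all $l\ge j$.

For some $l\ge j$ and some $t$ we have $\pi_{l+1}(f(t))\ne0$. Since $g$ is onto, $Q_{l+1}$ then contains a nonzero scalar. So $Q=D$.

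**Traces.** Each $D_j$ has a tracial state, hence so does $D$. A tracial state of $D$ restricts on $D_j$ to $\omega_j\otimes\tau^{\otimes j}$, for a tracial state $\omega_j$ of $C$, and
$$\omega_{j-1}=(\omega_j\otimes\tau)\circ\Phi_j .$$
On $I_j$, the trace $\tau$ is the integral of the normalized matrix trace against a probability measure. Only the first diagonal entry of $\Phi_j(f)(s)$ is nonscalar. Two tracial states of $D$ therefore satisfy
$$\|\omega_{j-1}-\omega'_{j-1}\|\le N_j^{-1}\|\omega_j-\omega'_j\|\le\tfrac12\|\omega_j-\omega'_j\|$$
for all $j$. These norms are bounded by 2, so they all vanish. Thus $D$ has a unique tracial state.

**$K$-theory.** The inclusion $\mathbb C1\subset C$ is a homotopy equivalence. So each $D_j$ is nuclear, satisfies the UCT, and has $(K_0,[1],K_1)\cong(\mathbb Z,1,0)$. The connecting maps are unital, so the same holds for $D$, and for $D\otimes\mathcal Z$. Classification now gives $D\otimes\mathcal Z\cong\mathcal Z$. ∎

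### Proof of Theorem E

Choose a homeomorphism of a compact metric space $X$ with dense periodic points and entropy $c$. For $c=0$ take a point, and for $c=\infty$ take the shift on $[0,1]^{\mathbb Z}$. Otherwise take the two-sided beta-shift with base $e^c$ [W, §7.3]. Its periodic points are dense, because any admissible word followed by enough zeros can be repeated periodically.

Periodic orbits show that the induced system $(C(X),\beta)$ is residually finite. Let $\alpha$ be the automorphism constructed from it in Proposition 7.2. Then $\mathrm{id}_A\otimes\alpha$ is an automorphism of $A\otimes\mathcal Z\cong A$ with $\mathrm{ht}=c$.

This system is the closure of an increasing union of systems $(C\otimes E_j,\tilde\beta\otimes\gamma_j)$. Here $C$ is commutative, $E_j=A\otimes\mathcal Z^{\otimes(j+1)}$, and $\mathrm{ht}(\gamma_j)=0$. By [KL, Propositions 3.1 and 4.2], we have $\mathrm{hc}(\tilde\beta)=\mathrm{ht}(\tilde\beta)=c$ and $\mathrm{hc}(\gamma_j)=0$.

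Since $C$ is commutative, $C\otimes E_j$ is the injective Banach space tensor product, on which $\mathrm{hc}$ is subadditive [KL, Proposition 7.1]. Monotonicity and continuity of $\mathrm{hc}$ [KL, Proposition 2.1] now give $\mathrm{hc}(\mathrm{id}_A\otimes\alpha)=c$. ∎

### Proof of Theorem B

Tensoring with identity automorphisms reduces the theorem to the case $A=B=\mathcal Z$.

If $a$ or $b$ is infinite, then $c=\infty$, and any automorphisms with entropies $a$ and $b$ will do. These exist by Theorem E.

Otherwise, let $(\kappa_m,\kappa'_m)$ equal $(a,c-a)$ for even $m$ and $(c-b,b)$ for odd $m$. These numbers are nonnegative, and
$$\limsup\kappa_m=a,\qquad\limsup\kappa'_m=b,\qquad\kappa_m+\kappa'_m=c .$$
Apply Proposition 7.2 to $\beta_\kappa$ and $\beta_{\kappa'}$, obtaining $\alpha,\alpha'\in\operatorname{Aut}(\mathcal Z)$. By Proposition 6.1 their entropies are $a$ and $b$, and
$$\mathrm{ht}(\alpha\otimes\alpha')=\mathrm{ht}(\beta_\kappa\otimes\alpha')=\mathrm{ht}(\beta_\kappa\otimes\beta_{\kappa'})=c .\qquad ∎$$

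**Remark.** Theorem A remains true if the upper limit in the definition of entropy is replaced by a lower limit. The proof of Theorem B does use the upper limit, since the two factors attain their entropies along different sequences of times. It does not decide whether $\mathrm{ht}(\alpha\otimes\alpha)=2\,\mathrm{ht}(\alpha)$ always holds.
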